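\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.3cm,vmargin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand\A{\mathbb{A}}
\newcommand\HH{\mathbb{H}}
\newcommand\GL{\mathrm{GL}}
\newcommand\SL{\mathrm{SL}}
\newcommand\SO{\mathrm{SO}}
\newcommand\tr{\operatorname{tr}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\lev{\operatorname{lev}}
\newcommand\g{\mathfrak{g}}
\newcommand\m{\mathfrak{m}}
\newcommand\n{\mathfrak{n}}
\newcommand\q{\mathfrak{q}}
\newcommand\s{\mathfrak{s}}
\newcommand\w{\mathfrak{w}}
\newcommand\fr{\mathfrak{r}}
\newcommand\fl{\mathfrak{l}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cK{\mathcal{K}}
\newcommand\cR{\mathcal{R}}

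\title{Endoscopy and Higher Theta Correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{\bf Introduction}

The starting point of this paper is the work of Gan and Wan \cite{GW}, who solved the local and global period problems for the hyperboloid $\SO_{n-1}\backslash\SO_n$ by using the fact that all the relevant representations are theta lifts. We first explain why methods of this kind have reached only a thin part of the automorphic spectrum.

A cuspidal representation $\pi$ of a classical group $G(V)$ over a number field has an Arthur parameter
\[ \Psi(\pi)=\tau_1[l_1]\boxplus\dots\boxplus\tau_r[l_r], \]
where the $\tau_i$ are cuspidal representations of general linear groups and $[l]$ stands for the $l$-dimensional representation of $\SL_2$. The theta correspondence adds or removes a summand $\tau[l]$ in which $\tau$ is a \emph{character}. Its usefulness rests on three theorems.
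\begin{itemize}
\item[(a)] \emph{Functoriality} \cite{R1}: a nonzero lift has the expected parameter.
\item[(b)] \emph{The tower property} \cite{R2}: the first nonzero lift is cuspidal.
\item[(c)] \emph{Exhaustion} \cite{KR,M,GJS,JW,GQT,Y}: if $\tau[l]$ is a summand of $\Psi(\pi)$ with $l$ maximal, then $\pi$ is the theta lift of a cusp form on a smaller group. In the boundary case $l=0$, the lift is governed by a central L-value.
\end{itemize}
It is (c) that converts information on parameters into a formula for automorphic forms.

One would like the same theory for a cuspidal representation $\tau$ of $\GL_d$ with $d\ge2$. There is a natural candidate for the theta kernel. Given spaces with $\dim V=\dim W+dl$, put
\[ U=W\otimes S_{d-1}\oplus V,\]
where $S_{d-1}$ is the irreducible $\SL_2$-module of dimension $d-1$. Take a discrete automorphic representation of $G(U)$ with the simple parameter $\tau[\dim W+l]$, up to the small adjustments in Definition \ref{D:kernel}. Its Fourier coefficients along this $\SL_2$ are functions on $G(W)\times G(V)$, and we call the resulting integral transforms \emph{higher theta lifts}. For $d=2$ and symplectic groups, this is Ikeda's construction of Miyawaki lifts \cite{Ik}. Kernels of this type for general $d$ were introduced by Ginzburg \cite{G}, who used them to construct endoscopic lifts of globally generic representations. Jiang \cite{J} formulated the general construction and conjectured that it realizes the endoscopic transfer. His program is meant to answer a question of Arthur and Schmid (see \cite{JZ}), who asked for actual modules in place of character identities.

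The main obstacle has been (c). Its classical proofs go through the regularized Siegel--Weil formula, of which only initial steps are available for $d\ge2$ \cite{GS2}. Other constructions of non-generic cusp forms, namely the twisted descent \cite{JZ} and the double descent \cite{GS1}, concern generic parameters and are not lifts from smaller classical groups.

In this paper we prove (a), (b) and (c) for all unitary groups and all $\tau$. We also prove them for special orthogonal and symplectic groups when $d$ is even and $\tau$ has trivial central character, which includes every $\tau$ of symplectic type. The group need not be quasi-split and $\pi$ need not be generic or tempered. More precisely:
\begin{itemize}
\item higher theta lifts are functorial and have the tower property (Theorems \ref{T:fun} and \ref{T:tower});
\item if $l\ge l_i$ for all $i$, then $\tau[l]$ is a summand of $\Psi(\pi)$ if and only if $\pi$ is the higher theta lift of a cuspidal representation of some $G(W)$ with $\dim W=\dim V-dl$ (Theorem \ref{T:main}, our main result);
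\item for $l=0$ and tempered data of the appropriate parity, some lift of $\pi$ is nonzero if and only if $L(\frac12,\tau\times\pi^\vee)\neq0$ (Theorem \ref{T:central});
\item consequently \emph{every} cuspidal representation of a unitary group is an iterated lift, one summand at a time, with kernels built from simple parameters. The same holds for every cuspidal representation with generic parameter of an odd special orthogonal group (Corollary \ref{C:all}).
\end{itemize}

Like the argument near the end of \cite{GW}, our proof of (c) needs no inner product formula. Following an idea of M{\oe}glin \cite{M} for $d=1$, we build from $\pi$ a tower of residual Eisenstein series $\cR_1,\cR_2,\dots$. Each step adds Jordan blocks $[d,d]$ to a nonzero Fourier coefficient, and these blocks are centralized by an $\SL_2$. Either they can be raised to $[d+1,d-1]$, or this $\SL_2$ acts trivially. Raising is due to Jiang, Liu and Savin \cite{JLS}, and a single step of it was used for descents in \cite{JLXZ}. The new point is that a trivial action forces a specific exponent in the constant term, and that this exponent first occurs after exactly $c=\dim V-dl$ steps. So $\cR_c$ has a coefficient of type $[(d+1)^c,(d-1)^c,1^{\dim V}]$ which pairs nontrivially with $\pi$. The blocks of size $d+1$ then strip the parameter down to a simple one, and the blocks of size $d-1$ form the kernel.

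The paper is organized as follows. In \S\ref{S:FC} we prove the lemma that compares Fourier coefficients, and in \S\ref{S:loc} we carry out the unramified computations. The residual representations are constructed in \S\ref{S:res}. We prove (a) and (b) in \S\ref{S:theta}, and (c) in \S\ref{S:exh}.

\section{\bf Fourier Coefficients}\label{S:FC}

\subsection{\bf Groups and parameters.}
Let $k$ be a number field with ad\`eles $\A$, let $\psi$ be a nontrivial character of $k\backslash\A$, and write $[G]=G(k)\backslash G(\A)$. We consider three cases.
\begin{itemize}
\item[(U)] $E/k$ is quadratic, $V$ is Hermitian or skew-Hermitian, and $G(V)=\mathrm U(V)$.
\item[(O)] $E=k$, $V$ is quadratic, and $G(V)=\SO(V)$.
\item[(Sp)] $E=k$, $V$ is symplectic, and $G(V)=\mathrm{Sp}(V)$.
\end{itemize}
The hyperbolic plane is denoted by $\HH$. A \emph{discrete representation} is the space of smooth vectors of an irreducible summand of $L^2([G(V)])$. In Case O, the group $\SO(\HH)$ thus has no discrete or cuspidal representations.

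Put $\tau[l]=\tau|\cdot|^{(l-1)/2}\boxplus\dots\boxplus\tau|\cdot|^{(1-l)/2}$, and let $\tau[0]$ be empty. From the endoscopic classification we use only the existence of weak transfers \cite{A,Mok,CZ,Is}; see \cite{AGIKMS,HD} for the completion of its foundations. Namely, the Satake parameters of a discrete representation $\pi$ agree at almost all places with those of an isobaric sum $\Psi(\pi)=\boxplus_i\tau_i[l_i]$ over $E$, with $\tau_i$ unitary, cuspidal and conjugate self-dual. This sum is unique \cite{JS}, and in Case U it is determined by the split places \cite{Ram}. It is \emph{generic} if all $l_i=1$.

Throughout, $\tau$ is a unitary conjugate self-dual cuspidal representation of $\GL_d(\A_E)$ with $d\geq2$ and central character $\omega_\tau$. \emph{In Cases O and Sp we assume that $d$ is even and $\omega_\tau=1$.} A finite place is \emph{good} if all the data are unramified there and, in Case U, it splits in $E$. At such a place in Case U, we choose a place of $E$ above it and regard $G(V)$ as a general linear group.

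For an isotropic subspace $L\subset V$, let $P_L$ be its stabilizer, with Levi factor $\GL(L)\times G(L^\perp/L)$. A constant term along $P_L$ has \emph{exponent} $x$ if the real split centre of $\GL(L)$ acts on it by a character of absolute value $\delta_{P_L}^{1/2}|\det|_E^x$.

\subsection{\bf Coefficients attached to $\mathfrak{sl}_2$-triples.}
Let $G=G(U)$, with Lie algebra $\g$ over $k$ and trace form $\langle-,-\rangle$. Let $\cE$ be a discrete representation of $G$. If $N=\exp\n$ is unipotent and $X\in\g$ is orthogonal to $[\n,\n]$, put $\psi_X(\exp x)=\psi(\langle X,x\rangle)$ and
\[ \varphi_{\n,X}(g)=\int_{[N]}\varphi(ug)\,\overline{\psi_X(u)}\,du\qquad(\varphi\in\cE). \]
We write $\g^h_i$ for the eigenspaces of a semisimple element $h$, and $\g^e,\g^f$ for the centralizers of nilpotent elements $e,f$. For an $\mathfrak{sl}_2$-triple $(e,h,f)$, the space $\g^h_1$ is symplectic under $\langle f,[-,-]\rangle$. Let $\theta_\Phi$ be the associated theta functions, which transform by $\psi_f$ under $\exp\g^h_{\ge2}$. For $m$ in the centralizer of the triple, or in its double cover, set
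\[ \cF_f(\varphi,\Phi)(m)=\int_{[\exp\g^h_{\geq1}]}\varphi(um)\,\overline{\theta_\Phi(um)}\,du. \]
This is an ordinary Fourier coefficient if $\g_1^h=0$.

Suppose that $G(V)$ centralizes the triple. If it preserves a rational Lagrangian in $\g^h_1$, we let it act linearly on the corresponding Schr\"odinger model. This covers all that we need in Cases O and Sp. In Case U, if the $V$-isotypic part of $\g_1^h$ is $V\otimes V'$, the splittings of the cover are labelled by the unitary Hecke characters $\chi$ of $E$ which restrict to $\omega_{E/k}^{\dim V'}$ on $\A^\times$ \cite{K}. At a good place there is an invariant Lagrangian, and the action on its Schr\"odinger model is the unitary linear action twisted by $\chi\circ\det$. Labels multiply in direct sums, and a rational invariant Lagrangian gives the label $1$.

\subsection{\bf Deformation.}\label{SS:def}
We use the deformation method of Gomez, Gourevitch and Sahi \cite{GGS}, refined to keep track of a period and an exponent. Fix a triple $(e,h,f)$, a reductive subalgebra $\m$ of its centralizer, the derivative $Z\in\m$ of a cocharacter $y\mapsto y^Z$, and $A\in\m$, in one of two situations:
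\begin{itemize}
\item[(C)] $A=0$. Put $\q=\m^Z_{>0}$, $\s=\g^h_1\cap\g^Z_0$ and $T=\infty$.
\item[(N)] $A$ and $Z$ are the nilnegative and neutral elements of a triple in $\m$. Put $\q=\m^Z_{\geq2}$, $\s=(\g^h_1\cap\g^Z_0)\oplus\m^Z_1$ and $T=1$.
\end{itemize}
Let $X=f+A$. For $0<t<T$, let $\g^t_i$ be the eigenspaces of $h+tZ$, and put $\n_t=\g^t_{>1}+\q$. Let $\w^\pm$ be the part of $\g^t_1$ on which $\pm Z$ is positive, and call $t$ \emph{critical} if $\w^++\w^-\ne0$. The element $X$ defines a character of $\n_t$ and a symplectic form on $\s$.

Let $M$ be a product (possibly empty) of groups $G(V)$ which centralizes $e,h,f,Z,A$ and normalizes $\m$, and let $\xi$ be a cusp form on $M$. For non-critical $t$, and theta functions $\theta_\Phi$ attached to $\s$, define
\[ \lambda_t(\varphi,\Phi)=\int_{[M]}\int_{[\exp(\n_t+\s)]}\varphi(um)\,\overline{\theta_\Phi(um)}\,\xi(m)\,du\,dm. \]
Write $\lambda_0$ and $\lambda_T$ for its values when $t$ is near $0$ and near $T$. They have the following meaning.

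First take the constant term of $\cF_f$ along $\exp\q$ in situation (C), or the coefficient $\cF_A$ of $\cF_f$ in situation (N), and integrate against $\xi$. Let $\fl^\pm$ be the part of $\g_1^h$ on which $\pm Z$ is positive. Unfolding the theta function along $\fl^+$ turns this period into
\begin{equation}\label{E:unf}
\int_{\fl^-(\A)}\lambda_0\big(\exp(x)\varphi,\Phi(x)\big)\,dx,
\end{equation}
with $\Phi$ taken in the mixed model. Letting $\Phi$ approach a delta function, we see that the period vanishes identically if and only if $\lambda_0$ does. At the other end, in situation (C), the form $\lambda_T$ is the constant term of $\varphi$ along $\exp\g^Z_{>0}$, followed by $\cF_f$ on the Levi factor and by integration against $\xi$.

In situation (C), say that $\lambda_t$ has \emph{weight} $\kappa$ if the elements $y^Z$, for $y\in\mathbb R_{>0}\subset\A^\times$, act on it through a character of absolute value $|y|^{\kappa+\frac12\tr(Z|\n_t)}$. For $\lambda_T$, this is the usual normalized exponent of a constant term. The same is true for $\lambda_0$ and the constant term of $\cF_f$: in \eqref{E:unf}, the Weil representation and the change of variables together contribute $|y|^{-\frac12\tr(Z|\fl^+)}$, while $\tr(Z|\g^h_{\ge2})=0$.

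Now let $t$ be critical, with nearby values $t^-<t<t^+$, so that $\n_{t^\pm}=\n_t+\w^\pm$. Consider the form $\langle X,[-,-]\rangle$ on $\n_t+\w^++\w^-+\s$. The $(h+tZ)$-weights of $[A,\q]$ are $\ge0$ and those of $[A,\s+\w^\pm]$ are $>-1$. It follows that $\n_t$ lies in the radical, that $\s$ is orthogonal to $\w^\pm$, and that $\w^\pm$ are isotropic. The radical of $\w^++\w^-$ is $\g^f\cap\g^t_1$. It lies in $\w^+$, since $h$ has no positive weights on $\g^f$. Its part in $\m$ is already in $\q$, and we call its part in $\m^\perp$ by the name $\fr$. The dual of $\fr$ is $\g^e\cap\m^\perp\cap\g^t_{-1}$, whose rational points we call \emph{modes}. Fourier expansion along $\fr$, followed by the exchange of roots \cite[\S7.1]{GRS}, gives
\begin{equation}\label{E:cross}
\varphi_{\n_{t^-},X}(g)=\sum_{\text{modes }Y}\ \int_{\w^-(\A)}\varphi_{\n_{t^+},X+Y}(\exp(x)g)\,dx.
\end{equation}
Conversely, $\varphi_{\n_{t^+},X+Y}$ is recovered from the $Y$-th term by an integral over $(\w^+\cap[e,\g])(\A)$. Because $\varphi$ is smooth of uniform moderate growth, integration by parts in the dual variables shows that these sums and integrals converge absolutely, with bounds of moderate growth in $g$. They may therefore be interchanged with the integral against $\xi\overline{\theta_\Phi}$.

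\begin{lem}\label{L:def}
In situation {\rm(C)}, put $\delta=\frac12\tr(Z\,|\,\g^f\cap\m^\perp\cap\g^Z_{>0})$.
\begin{itemize}
\item[(i)] If $\lambda_0=0$, then $\lambda_T=0$. In situation {\rm(C)}, if $\lambda_0$ has weight $\kappa$, then $\lambda_T$ has weight $\kappa-\delta$.
\item[(ii)] If at every critical value the terms $Y\neq0$ of \eqref{E:cross} contribute $0$ to $\lambda_{t^-}$, then the converses of both statements hold.
\end{itemize}
\end{lem}

\begin{proof}
It suffices to cross one critical value. Let $\lambda'$ be the contribution of $Y=0$ to $\lambda_{t^-}$. By \eqref{E:cross}, the function $r\mapsto\lambda_{t^-}(\exp(r)\varphi,\Phi)$ on $\fr(\A)$ is the Fourier transform of a finite measure. This measure is the image of the terms of \eqref{E:cross}, weighted by $\xi\overline{\theta_\Phi}$, under $(m,Y)\mapsto\mathrm{Ad}(m)^{-1}Y$. Its mass at $0$ is $\lambda'(\varphi,\Phi)$. Hence $\lambda'$ vanishes if $\lambda_{t^-}$ does, and it inherits any eigencharacter of $y^Z$. Under the hypothesis of (ii), $\lambda'=\lambda_{t^-}$.

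Since $M(\A)$ preserves the Haar measures on $\w^\pm(\A)$, we have
\[ \lambda'(\varphi,\Phi)=\int_{\w^-(\A)}\lambda_{t^+}(\exp(x)\varphi,\Phi)\,dx, \]
and similarly in the other direction. So $\lambda'$ and $\lambda_{t^+}$ vanish together, and their eigencharacters differ by $|y|^{\tr(Z|\w^-)}$. By the duality between $\w^-$ and $\w^+$ modulo the radical,
\[ \tr(Z|\n_{t^+})-\tr(Z|\n_{t^-})=\tr(Z|\fr)-2\tr(Z|\w^-). \]
Thus the weight drops by $\frac12\tr(Z|\fr)$. In situation (C), these numbers add up to $\delta$.
\end{proof}

\section{\bf Degenerate Principal Series}\label{S:loc}

In this section we work at a good place $v$. Put $n=\lfloor d/2\rfloor$, and let $\chi_1,\dots,\chi_d$ be the unramified characters making up $\tau_v$. In Cases O and Sp, our assumption on $\tau$ lets us arrange that $\chi_{d+1-i}=\chi_i^{-1}$. We give the $\mathfrak{sl}_2$-module $S_m$ a weight basis $s_1,\dots,s_m$ with $fs_j=s_{j-1}$.

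\subsection{\bf A bound on ranks.}
Consider the flags $(Y_i)$ in $U$ whose successive quotients have dimensions $a$ ($n$ times), $c$, and $a$ ($d-n$ times). In Cases O and Sp we take all self-dual flags of this type. For a representation $\sigma$ of the group of the middle quotient, let $I_a(\sigma)$ be the normalized induction of
\[ \chi_1\circ\det,\ \dots,\ \chi_n\circ\det,\ \sigma,\ \chi_{n+1}\circ\det,\ \dots,\ \chi_d\circ\det. \]
In Cases O and Sp only the factors up to $\sigma$ are independent, and in Case O we add the outer conjugate. When $c=0$ we delete the middle step and write $I_a$. A discrete representation with parameter $\Psi_0\boxplus\tau[a]$ has, at almost all good places, a component which is a subquotient of such an $I_a(\sigma)$, with $c=\dim U-da$.

Call $X\in\g$ \emph{adapted} to a flag if it preserves the flag and is zero on all the quotients except possibly the middle one. Then $X^d$ factors through the middle quotient, so it has rank $\le c$.

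\begin{lem}\label{L:rank}
If the twisted Jacquet module $I_a(\sigma)_{N,\psi_X}$ is nonzero, then some element of $X+\n^\perp$ is adapted to some flag.
\end{lem}

\begin{proof}
For a flag, let $P'$ be the group of elements of its stabilizer which act trivially on the middle quotient. Its unipotent elements act trivially on the inducing representation. By the localization principle \cite[\S6]{BZ}, $\psi_X$ is trivial on $N\cap P'$ for some flag. This means that $X\in\n^\perp+\mathrm{Lie}(P')^\perp$, and $\mathrm{Lie}(P')^\perp$ is the space of adapted elements.
\end{proof}

\begin{lem}\label{L:slice}
In situation {\rm(C)} of \S\ref{SS:def}, suppose that $\cE_v$ is a subquotient of $I_a(\sigma)$, and that $\s=0$ unless we are in Case U. Let $Y$ be a mode, let $\mathfrak u\subset\mathrm{Lie}(M)$ be a nilpotent subalgebra commuting with $Y$, and let $D_0\in\mathrm{Lie}(M)$ define a character of $\mathfrak u$. Integrate the $Y$-th term of \eqref{E:cross} against $\overline{\theta_\Phi}$ over $\s$, and suppose that the $(\mathfrak u,D_0)$-coefficient of the result is not identically zero. Then there is $X\in f+\g^e(k_v)$ such that $X^d$ has rank $\leq c$, and $X$ agrees with $Y$ on $\fr$, with $0$ on $\q$, and with $D_0$ on $\mathfrak u$.
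\end{lem}

\begin{proof}
Over $k_v$, the space $\s$ has an $M$-stable Lagrangian $\fl$. By the Stone--von Neumann theorem, $\cE_v$ has a nonzero twisted Jacquet module for $\n'=\n_{t^+}+\fl+\mathfrak u$ and the character $f+Y+D_0$. Lemma \ref{L:rank} gives $X\in f+Y+D_0+\n'^\perp$ with $X^d$ of rank $\le c$. The group $\exp(\g^{t^+}_{>1}+\fl)$ preserves this coset, and
\[ \n'^\perp\subset[f,\g^{t^+}_{>1}+\fl]+\g^e. \]
All the components of $X-f$ have $(h+t^+Z)$-weight $>-2$. So by conjugation under this group we can remove the components in $[f,\g]$, one weight at a time.
\end{proof}

\subsection{\bf Graded flags.}
Let $U=W\otimes S_m\oplus V$ with $m=d\pm1$, and let $f$ act on $S_m$. Give $V$ the degree $0$. Give $W\otimes s_j$ the degree $j-n$ if $m=d-1$, and $j-n-1$ if $m=d+1$. Let $N$ be the unipotent group which raises degrees, and put
\[ J(I)=I_{N,\psi_f}\otimes\delta_N^{-1/2}. \]
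For even $d$ we have $N=\exp\g^h_{\ge2}$. For odd $d$ it is enlarged by an invariant Lagrangian of $\g^h_1$. In both cases $J$ is exact and is the local form of $\cF_f$. More precisely, $\cF_f$ factors through $J(\cE_v)$ twisted by the inverses of the labels of the splittings.

Each $N$-orbit of flags contains exactly one graded flag. By Mackey theory and the proof of Lemma \ref{L:rank}, $J(I_a(\sigma))$ has a finite filtration whose pieces are spaces of compactly supported sections over the graded flags to which $f$ is adapted. For such a flag with stabilizer $P$, the inducing representation gets twisted by
\begin{equation}\label{E:mod}
\delta_P^{1/2}\cdot\big|\det(\n/\n\cap\mathrm{Lie}(P))\big|\cdot\delta_N^{-1/2}.
\end{equation}
To evaluate this, choose a basis compatible with the grading and the flag. Let $\lev p$ be the least $i$ such that the basis vector $p$ lies in $Y_i$. Inspecting each pair of opposite roots, one finds that in Case U the character \eqref{E:mod} takes a diagonal element $(z_p)$ to $\prod_p|z_p|^{\frac12\sum_q\varsigma(p,q)}$, where
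\[ \varsigma(p,q)=\begin{cases}\sgn(\lev q-\lev p)&\text{if }\deg p=\deg q,\\ \sgn(\deg q-\deg p)&\text{if }\lev p=\lev q,\\ 0&\text{otherwise.}\end{cases} \]
In the other cases the product is over one $p$ from each dual pair $\{p,p^*\}$, and the term $q=p^*$ is omitted in Case O and counted twice in Case Sp. For sets of basis vectors $\mathbf x,\mathbf y$, we write $\varsigma(\mathbf x,\mathbf y)$ for the sum over all pairs.

\begin{prop}\label{P:desc}
Let $m=d+1$ and $\dim W=c$. As a representation of $G(V)$, the module $J(I_a(\sigma))$ is a subquotient of a multiple of $I_{a-c}$.
\end{prop}

\begin{proof}
Let $f$ be adapted to $(Y_i)$. Since $f^d$ has rank exactly $c$, the map $f^{d-n}$ is onto $Y_{n+1}/Y_n$ and $f^n$ is injective on this quotient. As $f^{d+1}=0$, it follows that $f$ is zero on it. So $fY_i\subset Y_{i-1}$ for all $i$, whence $\mathrm{im}f^{d+1-i}\subset Y_i\subset\ker f^i$. Thus
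\[ Y_i=W\otimes\langle s_1,\dots,s_i\rangle\oplus Y_i', \]
where $(Y'_i)$ is a flag in $V$ of the type that defines $I_{a-c}$. The middle quotient lies in a single degree, so $N\cap P$ acts trivially on $\sigma$. For a basis vector $p\in V$ of level $i$ and a string $\mathbf x=(w\otimes s_j)_j$, we have
\[ \varsigma(p,\mathbf x)=\sgn(n+1-i)+\sgn(i-n-1)=0. \]
So on $G(V)$, the character \eqref{E:mod} is exactly the one required for normalized induction.
\end{proof}

\begin{prop}\label{P:hecke}
Let $m=d-1$, $\dim V=\dim W+dl$ and $b=\dim W+l$. Let $\sigma'\boxtimes\pi'$ be an irreducible unramified subquotient of the $G(W)\times G(V)$-module $J(I_b)$. If $l\ge0$, the Satake parameter of $\pi'$ is the sum of those of $\sigma'^\vee\otimes\omega_{\tau_v}$ and $\tau_v[l]$. If $l<0$, that of $\sigma'^\vee\otimes\omega_{\tau_v}$ is the sum of those of $\pi'$ and $\tau_v[-l]$.
\end{prop}

\begin{proof}
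If $f$ is adapted to a graded flag, then $\mathrm{im}f^{d-i}\subset Y_i\subset\ker f^i$. So $Y_i$ is given by a graded subspace of $W\otimes s_i\oplus V$. For $i\ne n$ this subspace is a sum $W_i\otimes s_i\oplus V_i$, while for $i=n$ it is a subspace $\Gamma\subset W\oplus V$. The remaining conditions say that
\begin{align*}
&W\supset W_1\supset\dots\supset W_{n-1}\supset\mathrm{pr}_W\Gamma\supset\Gamma\cap W\supset W_{n+1}\supset\dots\supset W_{d-1}\supset0,\\
&0\subset V_1\subset\dots\subset V_{n-1}\subset\Gamma\cap V\subset\mathrm{pr}_V\Gamma\subset V_{n+1}\subset\dots\subset V_{d-1}\subset V
\end{align*}
are flags. They are self-dual in Cases O and Sp. Their middle quotients are identified by $\Gamma$; call this space $W_\circ$. Number the other quotients of each flag $1,\dots,d$ from left to right, and let $m_i$ and $m_i'$ be their dimensions in $W$ and $V$. There are finitely many orbits of $G(W)\times G(V)$. The stabilizer consists of the pairs in the corresponding parabolic subgroup $P_W\times P_V$ which agree on $W_\circ$.

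A basis vector of the $i$-th quotient of $W$ gives a string $\mathbf x_i$ of $d-1$ vectors, whose levels are $1,\dots,d$ with $i$ omitted. A basis vector of the $i$-th quotient of $V$ gives one vector $\mathbf y_i$ of degree $0$ and level $i$. A basis vector of $W_\circ$ gives a string with the degrees and levels of $\mathbf x_n\cup\mathbf y_n$. Counting the vectors of level $i$ gives $m'_i=m_i+l$. Put $\epsilon_i=1$ for $i\leq n$ and $\epsilon_i=-1$ for $i>n$. Directly from the definition,
\[ \varsigma(\mathbf x_i,\mathbf x_j)=\sgn(i-j),\qquad\varsigma(\mathbf y_i,\mathbf y_j)=\sgn(j-i),\qquad\varsigma(\mathbf y_i,\mathbf x_j)=\epsilon_i\delta_{ij}. \]
For instance, if $j<i$, the first sum has $i-j$ terms $+1$ and $i-j-1$ terms $-1$. It follows that $\varsigma(\mathbf y_i,\mathbf x_n\cup\mathbf y_n)=\epsilon_i$ and $\varsigma(\mathbf x_i,\mathbf x_n\cup\mathbf y_n)=-\epsilon_i$.

Apart from $\varsigma(\mathbf y_i,\mathbf x_i)$, these numbers are those which make up $(\delta_{P_W}\delta_{P_V})^{1/2}$. In Cases O and Sp, a pair $(p,p^*)$ contributes only when $\deg p=0$, and then it contributes to \eqref{E:mod} as it does to this modulus character. Hence the piece of $J(I_b)$ given by the orbit is the normalized induction from $P_W\times P_V$ of
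\begin{itemize}
\item the characters $(\omega_{\tau_v}\chi_i^{-1}|\cdot|^{-\epsilon_im'_i/2})\circ\det$ of the $\GL_{m_i}$,
\item the characters $(\chi_i|\cdot|^{\epsilon_im_i/2})\circ\det$ of the $\GL_{m'_i}$,
\item the compact induction of $\omega_{\tau_v}\circ\det$ from the diagonal to $G(W_\circ)\times G(W_\circ)$.
\end{itemize}
On the last of these, the actions of the two Bernstein centres agree up to duality and the twist by $\omega_{\tau_v}$. The proposition now follows from the identity of segments
\[ |\cdot|^{\pm m/2}[m+l]=|\cdot|^{\pm(m+l)/2}[m]\boxplus1[l]\qquad(l\geq0). \qedhere\]
\end{proof}

\section{\bf Residual Representations}\label{S:res}

Say that a discrete representation $\cR$ has \emph{order $a$} if $\Psi(\cR)=\Psi_0\boxplus\tau[a]$ and every cuspidal component of every constant term of $\cR$ has the form
\begin{equation}\label{E:order}
\tau|\cdot|^{-(a-1)/2}\otimes\tau|\cdot|^{-(a-3)/2}\otimes\dots\otimes\tau|\cdot|^{-(a-2m+1)/2}\otimes\pi',\qquad 0\le m\le a/2.
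\end{equation}
Here $\pi'$ is a cuspidal representation of a classical group, necessarily with parameter $\Psi_0\boxplus\tau[a-2m]$. The constant term of such an $\cR$ along $P_L$ vanishes unless $\dim L=di$ for some $i$, and then it has exponent $-(a-i)/2$. The word \emph{simple} will refer to the parameter $\tau[b]$ in Cases U and O, and to $\tau[b]\boxplus1$ in Case Sp.

\begin{lem}\label{L:simple}
A discrete representation $\cE$ with the simple parameter attached to $\tau[b]$ has order $b$. If $\dim L=di$, its constant terms along $P_L$ restrict to $G(L^\perp/L)$ as elements of the discrete spectrum, with the simple parameter attached to $\tau[b-2i]$.
\end{lem}

\begin{proof}
By uniqueness of isobaric decompositions, a cuspidal component has the form $\tau|\cdot|^{x_1}\otimes\dots\otimes\tau|\cdot|^{x_m}\otimes\pi'$ with $x_j\in\frac{b-1}2+\mathbb Z$. At a good place $\cE_v$ is a subquotient of $I_b$. By the geometric lemma, the characters $\chi_i|\cdot|^{x_{j'}}$ with $j'\le j$ then form a union of initial parts of the segments $\chi_i|\cdot|^{-(b-1)/2},\dots,\chi_i|\cdot|^{(b-1)/2}$. By the bounds of \cite{JS}, distinct $\chi_i$ do not differ by an integral power of $|\cdot|$. Hence $x_j=j-(b+1)/2$. These numbers are negative, so the last assertion follows from Langlands' criterion \cite[I.4.11]{MW}.
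\end{proof}

For a discrete representation $\cR$ of $G(V)$, let $M(s,\cR)$ be the global intertwining operator on the representation of $G(V\oplus\HH^d)$ induced from $\tau|\cdot|^s\otimes\cR$. On vectors unramified outside a finite set $S$, it is the product of the local operators at $S$ with
\begin{equation}\label{E:GK}
\frac{L^S(s,\tau\times\Psi(\cR)^\vee)\,L^S(2s,\tau,\rho)}{L^S(s+1,\tau\times\Psi(\cR)^\vee)\,L^S(2s+1,\tau,\rho)}.
\end{equation}
Here $\rho$ is the Asai representation of sign $(-1)^{\dim V}$ in Case U, the symmetric square for odd orthogonal groups, and the exterior square otherwise.

\begin{lem}\label{L:res}
Let $\cR$ have order $a$, with $\Psi(\cR)=\Psi_0\boxplus\tau[a]$. Assume one of the following.
\begin{itemize}
\item We have $a\geq1$, and all the summands $\tau_i[l_i]$ of $\Psi_0$ have $l_i\le a$. Moreover, either $\cR$ is cuspidal or $\tau[a]$ is not a summand of $\Psi_0$.
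\item We have $a=0$, and $M(s,\cR)$ has a pole at $1/2$.
\end{itemize}
Then $G(V\oplus\HH^d)$ has a discrete representation $\cR^+$ of order $a+2$ whose constant term along $\GL_d\times G(V)$ is nonzero and takes values in $\tau|\cdot|^{-(a+1)/2}\otimes\cR$.
\end{lem}

\begin{proof}
Put $s_1=(a+1)/2$. If $a\ge1$, then at $s_1$ every Rankin--Selberg factor in \eqref{E:GK} is evaluated at a point $\geq1$. So none of them vanishes \cite{JS,Sh}, the denominator is finite, and the numerator has a pole. A local intertwining operator is not identically zero at any point. So $M(s,\cR)$ has a pole at $s_1$ in both cases.

Consider the Eisenstein series induced from $\tau|\cdot|^s\otimes\cR$. Its cuspidal components are obtained from those in \eqref{E:order} by moving the new block $\tau|\cdot|^s$ to the right, possibly reflecting it at $\pi'$, and then moving it back to the left. Each step is a rank one intertwining operator for cuspidal data. In the right half plane, such an operator has at most simple poles, and they produce discrete representations \cite[IV.3.11]{MW}. We examine the steps at $s=s_1$.
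\begin{itemize}
\item The steps to the right are operators for $\GL_d\times\GL_d$ at points $\geq2$, so they are holomorphic.
\item The reflection is holomorphic if $m\geq1$. Otherwise its residue would have a parameter containing $\tau|\cdot|^{s_1}$, hence also $\tau|\cdot|^{s_1-1}$, and the latter does not occur in $\Psi(\pi')$.
\item The step back past the $j$-th block is an operator for $\GL_d\times\GL_d$ at the point $j$. It has a pole only for $j=1$.
\end{itemize}
Thus only the term with $\tau|\cdot|^{-s}$ in the first position can have a pole, and this pole is simple. The residue of the Eisenstein series is therefore nonzero and has the cuspidal components \eqref{E:order} with $a+2$ in place of $a$. It is square-integrable by Langlands' criterion, and we take an irreducible summand.
\end{proof}

\section{\bf Higher Theta Correspondence}\label{S:theta}

\subsection{\bf Definition and functoriality.}
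Let $\dim W=c$ and $\dim V=c+dl$ with $l\in\mathbb Z$. Put
\[ U=W\otimes S_{d-1}\oplus V,\qquad b=c+l, \]
so that $\dim U=db$. Let $(e,h,f)$ be the triple acting on $S_{d-1}$. It is centralized by $G(W)\times G(V)$. If $d$ is even, then $\g^h_1=0$, and we put $\chi_V=\chi_W=1$. If $d$ is odd, then $\g_1^h\cong W\otimes V$, and we fix labels $\chi_W$ and $\chi_V$ for the splittings over $G(V)$ and $G(W)$ respectively. We keep the same labels when hyperbolic planes are added to or removed from $V$ and $W$.

\begin{defn}\label{D:kernel}
Let $\cE$ be a discrete representation of $G(U)$ with the simple parameter attached to $(\tau\otimes\chi_W)[b]$. The functions $\cK=\cF_f(\varphi,\Phi)$ on $[G(W)]\times[G(V)]$, for $\varphi\in\cE$, are the \emph{$\tau$-kernels of level $l$}. For cuspidal representations $\sigma$ of $G(W)$ and $\pi$ of $G(V)$, the functions
\[ \int_{[G(W)]}\cK(g,\cdot)\,\xi(g)\,dg\quad(\xi\in\sigma),\qquad\int_{[G(V)]}\cK(\cdot,g')\,\overline{\phi(g')}\,dg'\quad(\phi\in\pi) \]
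are the \emph{lifts} of $\sigma$ and of $\pi$. We say that $\pi$ \emph{is a $\tau$-lift of} $\sigma$ if
\[ \int_{[G(W)]\times[G(V)]}\cK(g,g')\,\xi(g)\,\overline{\phi(g')}\,dg\,dg'\neq0 \]
for some $\cE$, $\cK$, $\xi$ and $\phi$.
\end{defn}

Put $\chi=\omega_\tau\chi_W^{d-1}\chi_V^{-1}$. This character is trivial in Cases O and Sp.

\begin{thm}\label{T:fun}
Suppose that $\pi$ is a $\tau$-lift of $\sigma$ of level $l$. If $l\ge0$, then
\[ \Psi(\pi)=(\Psi(\sigma)\otimes\chi)\boxplus\tau[l]. \]
If $l<0$, then $\Psi(\sigma)\otimes\chi=\Psi(\pi)\boxplus\tau[-l]$.
\end{thm}

\begin{proof}
At almost all good places, $(\sigma_v^\vee\otimes\chi_V)\boxtimes(\pi_v\otimes\chi_W)$ is a quotient of $J(\cE_v)$. Apply Proposition \ref{P:hecke} to $\tau\otimes\chi_W$.
\end{proof}

\subsection{\bf Moment maps.}
An element of $f+\g^e$ has the form
\[ X=f+\sum_{j=0}^{d-2}A_j\otimes e^j+D+B+C. \]
Here $A_j\in\mathrm{End}(W)$, $A_0$ and $D$ lie in the Lie algebras of $G(W)$ and $G(V)$, and $C:W\otimes s_1\to V$ and $B:V\to W\otimes s_{d-1}$. Regarded as maps between $W$ and $V$, the operators $B$ and $C$ are adjoint up to a nonzero scalar.

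\begin{lem}\label{L:moment}
If $X^d=0$, then each $A_j$ is a polynomial in $P=(d-1)A_0$, and
\[ BC=\pm P^d,\qquad CB=-D^d,\qquad DC=-CP,\qquad PB=-BD. \]
\end{lem}

\begin{proof}
Identify $W$ with $W\otimes s_{d-1}$. Then $U=V\oplus\bigoplus_{i=0}^{d-2}X^iW$. For $x\in W$ and $y\in V$, we have
\[ X^{d-1}x=\sum_{i=1}^{d-1}X^{d-1-i}P_ix+Cx,\qquad Xy=Dy+By. \]
Here $P_1=P$. In general $P_{j+1}$ is $\tr(e^jf^j)A_j$ plus a noncommutative polynomial in $A_0,\dots,A_{j-1}$, and $\tr(e^jf^j)\neq0$. Apply $X$ to the first relation and substitute it into the result. Then $X^dx=0$ gives
\[ P_{i+1}=-P_iP,\qquad BC=-P_{d-1}P,\qquad DC=-CP. \]
The component of $X^dy$ in $V$ is $D^dy+CBy$. The last identity is the adjoint of the third.
\end{proof}

\subsection{\bf The tower property.}

\begin{thm}\label{T:tower}
\begin{itemize}
\item[(i)] If a lift of $\pi$ of level $l$ has a nonzero constant term along some $P_L\subset G(W)$, then $\pi$ has a nonzero lift of level greater than $l$ and of the same parity.
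\item[(ii)] The constant term along $P_L\subset G(V)$ of a lift of $\sigma$ of level $l$ vanishes unless $\dim L=di$ for some $i$ and $\sigma$ has a nonzero lift of level $l-2i$. In that case it has exponent $-(l-i)/2$.
\end{itemize}
\end{thm}

\begin{proof}
Let $L$ lie in one of the spaces $W,V$, and let $V_2$ be the other one. We use situation (C), where $\m$ is the Lie algebra of $G(W)\times G(V)$, the element $Z$ acts by $\pm1$ on $L$ and on a dual subspace, $M=G(V_2)$, and $\xi$ is the cusp form being lifted. We claim that nonzero modes contribute nothing.

Let $Y\neq0$ be a mode whose term does not vanish. Take $X$ as in Lemma \ref{L:slice}, so that $X^d=0$. Since $X$ is orthogonal to $\q$, whichever of $A_0,D$ acts on the space containing $L$ preserves $L$. By Lemma \ref{L:moment}, the $A_j$ then have no component of negative $Z$-weight. So $Y$ is the restriction of $C$ or $B$ to $L$, and we regard it as a map $L\to V_2$. By the first two identities of Lemma \ref{L:moment}, its image $L_2$ is isotropic. By the last two, the component of $X$ in $\mathrm{Lie}(M)$ preserves $L_2$.

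That component is therefore orthogonal to the Lie algebra of the unipotent radical $N_2$ of $P_{L_2}\subset M$. The group $N_2$ fixes $Y$. Expand the $Y$-th term, integrated against $\overline{\theta_\Phi}$, first along the centre of $N_2$ and then along $N_2$. By Lemma \ref{L:slice}, only the trivial characters can occur, so this function on $M(\A)$ is left invariant under $N_2(\A)$. The sum over all $Y\ne0$ is thus a finite sum of absolutely convergent series over $P_{L_2}(k)\backslash M(k)$ of $N_2(\A)$-invariant functions. It is orthogonal to $\xi$, which proves the claim.

By Lemma \ref{L:def}(ii), the constant term of the lift is governed by $\lambda_T$. Now apply Lemma \ref{L:simple}.

In case (i), $\lambda_T$ involves the constant term of $\cE$ along the stabilizer of $L\otimes S_{d-1}$. If it is nonzero, then $(d-1)\dim L=di$, so $d$ divides $\dim L$. Moreover $\pi$ has a nonzero lift to $G(L^\perp/L)$, by a kernel of order $b-2i$. Its level is $l+2(\dim L)/d$.

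In case (ii), $\lambda_T$ involves the constant term of $\cE$ along $P_L$. It gives kernels of level $l-2i$ and has exponent $-(b-i)/2$. Since $\delta=\frac12[E:k]\,c\dim L$, the exponent of the lift is $-(b-i)/2+c/2$.
\end{proof}

Part (i) applies also when $G(W)=\SO(\HH)$. There it shows that all lifts vanish, since $d$ does not divide $1$. The same remark applies to (ii).

\section{\bf Exhaustion}\label{S:exh}

\subsection{\bf The residual tower.}\label{SS:setup}
Let $\pi$ be a cuspidal representation of $G(V)$, and assume one of the following.
\begin{itemize}
\item[(H1)] We have $l\ge1$ and $\Psi(\pi)=\Psi_0\boxplus\tau[l]$, and all the summands of $\Psi_0$ have $l_i\le l$.
\item[(H0)] We have $l=0$, the parameter $\Psi(\pi)=\Psi_0$ is generic, and $M(s,\pi)$ has a pole at $1/2$.
\end{itemize}
Put $c=\dim V-dl\geq0$ and $b=c+l$. Starting from $\cR_0=\pi$, Lemma \ref{L:res} gives discrete representations $\cR_r$ of $G(V\oplus\HH^{dr})$, of order $l+2r$ and with parameter $\Psi_0\boxplus\tau[l+2r]$.

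\subsection{\bf Raising.}

\begin{prop}\label{P:raise}
There is a decomposition
\[ \HH^{dc}=(W^+\otimes S_{d+1})\oplus(W\otimes S_{d-1}),\qquad\dim W^+=\dim W=c, \]
with the following property. Let $f_c$ be the corresponding nilpotent element, and use the label $1$ for $G(V)$. Then
\[ \int_{[G(V)]}\cF_{f_c}(\varphi,\Phi)(g')\,\overline{\phi(g')}\,dg'\ne0 \]
for some $\varphi\in\cR_c$, some $\Phi$ and some $\phi\in\pi$.
\end{prop}

\begin{proof}
Put $\nu=2$ in Case Sp, where $c$ is even, and $\nu=1$ otherwise. We prove the statement with $r$ in place of $c$, for $r=0,\nu,2\nu,\dots,c$. It is clear for $r=0$. Assume it for some $r<c$, and work with $\cR_{r+\nu}$, $M=G(V)$ and $\xi=\overline\phi$.

Write $\HH^{\nu d}=S_d\otimes\HH'$, where $\HH'$ is split of dimension $2\nu$. Let $f$ be the sum of $f_r$ and the nilpotent element acting on $S_d$. Let $Z$ act by $\pm1$ on two complementary Lagrangians of $\HH'$. The isometry group of $\HH'$ is $\mathrm U(1,1)$, $\mathrm{Sp}_2$ or the split $\mathrm O_4$, in Cases U, O and Sp respectively. In each case the positive $Z$-eigenspace of its Lie algebra is a line. This line lies in an $\mathfrak{sl}_2$ with neutral element $Z$, which we take as $\m$.

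\smallskip
\emph{Step 1. In situation {\rm(C)}, the form $\lambda_T$ is nonzero.} By the construction of the tower, the iterated constant term of $\cR_{r+\nu}$ along $\GL_d^\nu$ runs through a dense subspace of the tensor product of $\cR_r$ with $\nu$ twists of $\tau$. On this we apply the Whittaker functionals of $\tau$ and the period for $f_r$, and the result is nonzero. For $\nu=1$, it is $\lambda_T$. For $\nu=2$, we pass from the degenerate to the neutral coefficient of type $[d,d]$ on $\GL_{2d}$, by \cite[Theorem C]{GGS}.

The constant term along $\GL_{\nu d}$ has exponent $-(l+2r+\nu)/2$. So $\lambda_T$ has weight
\begin{equation}\label{E:actual}
-\tfrac12[E:k]\,\nu\,d\,(l+2r+\nu).
\end{equation}

\emph{Step 2. The group $\SL_2$ acts nontrivially.} Consider the functions
\[ F(g)=\int_{[G(V)]}\cF_f(\varphi,\Phi)(gg')\,\xi(g')\,dg' \]
on $[\SL_2]$ or on its double cover. Suppose that all their non-constant Fourier coefficients vanish. Then each $F$ is left invariant under $\SL_2(k)$ and under the adelic points of a unipotent subgroup, so it is constant. A constant function has normalized exponent $-1$. Hence $\lambda_0$ has weight $-1$, and by Lemma \ref{L:def}(i) the form $\lambda_T$ has weight
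\[ -1-\delta=-\tfrac12\tr(Z\,|\,\g^f\cap\g^Z_{>0}). \]
We compute this trace. A Jordan block of $f_r$ of size $m$, including the blocks of size $1$ from $V$, contributes $[E:k]\,\nu\min(d,m)$ to the dimension of $\g^f\cap\g^Z_1$. The dimension of $\g^f\cap\g^Z_2$ is the number of irreducible summands of $S_d\otimes S_d$, of $\wedge^2S_d$, or of $\mathrm{Sym}^2(S_d\oplus S_d)$, according to the case. These numbers are $d$, $d/2$ and $2d$, that is, $\frac12[E:k]\nu^2d$. So the weight of $\lambda_T$ is
\begin{equation}\label{E:forced}
-\tfrac12[E:k]\,\nu\,\big(rd+r(d-1)+\dim V+\nu d\big).
\end{equation}
As $\lambda_T\ne0$, the numbers \eqref{E:actual} and \eqref{E:forced} are equal. This says that $r=\dim V-dl=c$, a contradiction.

\smallskip
\emph{Step 3. Raising.} By Step 2, we have $\lambda_0\neq0$ in situation (N) for some nonzero $A\in\m^Z_{-2}$. There are no modes for $t<1$. Indeed, an element of $\g^f\cap\g^t_1$ with $h$-weight $-i$ has $Z$-weight $>i+1$. So $i=0$ and the $Z$-weight is $2$, which places the element in $\m$. By Lemma \ref{L:def}(ii), $\lambda_T\neq0$.

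The element $f_{r+\nu}:=f+A$ has neutral element $h+Z$. Since $S_d\otimes S_2=S_{d+1}\oplus S_{d-1}$, it has the required form. At $t=1$ we have $\g^{h+Z}_1=\w^-\oplus\s\oplus\w^+$. No Jordan block of $f_r$ has size $d$, so $\g^f$ meets this space trivially, and $\dim\w^-=\dim\w^+$. Thus $\w^-$ is an $M$-stable isotropic subspace for $f_{r+\nu}$, and its orthogonal complement is $\w^-\oplus\s$. Unfolding the theta function along $\w^-$, as in \eqref{E:unf}, shows that the nonvanishing of $\lambda_T$ is the statement for $r+\nu$.
\end{proof}

\subsection{\bf Descent to a simple parameter.}
Keep the spaces $W^+$ and $W$ of Proposition \ref{P:raise}. Put $U=W\otimes S_{d-1}\oplus V$, and write $f_c=f^++f$, where $f^+$ acts on $W^+\otimes S_{d+1}$ and $f$ acts on $U$. Let $\mathcal D$ be the space of the functions $\cF_{f^+}(\varphi,\Phi)$ on $[G(U)]$, for $\varphi\in\cR_c$. If $d$ is odd, we use the label $\chi_W^{-1}$ for $G(U)$.

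\begin{prop}\label{P:simple}
The space $\mathcal D$ lies in the discrete spectrum of $G(U)$, and its irreducible summands have the simple parameter attached to $(\tau\otimes\chi_W)[b]$.
\end{prop}

\begin{proof}
At almost all good places, $\cR_c$ is a subquotient of some $I_{l+2c}(\sigma)$ with middle quotient of dimension $c$. By Proposition \ref{P:desc}, the functions in $\mathcal D$ are Hecke eigenfunctions there, with the stated eigenvalues. (In Case O, as usual, we use the Hecke operators invariant under the outer automorphism.) A square-integrable Hecke eigenfunction lies in the discrete spectrum, so it remains to prove square-integrability.

Let $L\subset U$ be isotropic. We use situation (C) for $f^+$, with $\m=\mathrm{Lie}\,G(U)$ and $M$ trivial. Let $X$ be as in Lemma \ref{L:slice}, with components $D\in\m$ and $B:U\to W^+\otimes s_{d+1}$. A mode is a part of $B$. Identify $W^+$ with $W^+\otimes s_{d+1}$. The ambient space is $U\oplus\bigoplus_{i=0}^dX^iW^+$, and the rank bound forces $\mathrm{im}X^d=X^dW^+$. For $u\in U$ we have
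\[ X^du=X^{d-1}Bu+X^{d-2}BDu+\dots+D^du. \]
Hence $B=0$, and all nonzero modes give zero.

By Lemma \ref{L:def}(ii), the constant term of $\mathcal D$ along $P_L$ vanishes unless $\dim L=di$. In that case it has exponent
\[ -(l+2c-i)/2+c/2=-(b-i)/2, \]
which is negative because $2i\le b$. So every constant term of $\mathcal D$ transforms under the split centre of the Levi factor by a negative exponent. These functions have uniform moderate growth, so they are square-integrable by the argument of \cite[I.4.11]{MW}. Their derivatives also lie in $\mathcal D$.
\end{proof}

\subsection{\bf Main results.}

\begin{prop}\label{P:main}
Under {\rm(H1)} or {\rm(H0)}, the representation $\pi$ is a $\tau$-lift of level $l$ of a cuspidal representation of $G(W)$.
\end{prop}

\begin{proof}
We use situation (N) for the triple of $f^+$, with $\m=\mathrm{Lie}\,G(U)$, $A=f$, $M=G(V)$ and $\xi=\overline\phi$. The form $\lambda_T$ is the period in Proposition \ref{P:raise}, because the labels $\chi_W^{-1}$ and $\chi_W$ multiply to $1$. So $\lambda_0\neq0$ by Lemma \ref{L:def}(i). By \eqref{E:unf}, the coefficient $\cF_f$ of some function in $\mathcal D$ pairs nontrivially with $\overline\phi$ over $[G(V)]$. (If $d=2$ or $c=0$, then $f=0$ and this is Proposition \ref{P:raise} itself.)

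This pairing is continuous on the smooth vectors of $L^2([G(U)])$. By Proposition \ref{P:simple}, it is therefore nonzero on a discrete representation as in Definition \ref{D:kernel}. So $\pi$ has a nonzero lift of level $l$.

By Theorem \ref{T:tower}(i), a nonzero lift of the largest level $l'\equiv l\pmod 2$ is cuspidal. So $\pi$ is a $\tau$-lift of level $l'$ of a cuspidal representation. If $l'\geq l+2$, then Theorem \ref{T:fun} makes $\tau[l']$ a summand of $\Psi(\pi)$, contrary to (H1) or (H0). Hence $l'=l$.
\end{proof}

\begin{thm}\label{T:main}
Let $\pi$ be a cuspidal representation of $G(V)$, and let $l\geq1$. Suppose that every summand $\tau_i[l_i]$ of $\Psi(\pi)$ has $l_i\le l$. Then the following are equivalent.
\begin{itemize}
\item[(i)] $\tau[l]$ is a summand of $\Psi(\pi)$.
\item[(ii)] $L^S(s,\tau\times\Psi(\pi)^\vee)$ has a pole at $s=(l+1)/2$.
\item[(iii)] $\pi$ has a nonzero lift by a $\tau$-kernel of level $l$.
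\item[(iv)] $\pi$ is a $\tau$-lift of a cuspidal representation $\sigma$ of some $G(W)$ with $\dim W=\dim V-dl$.
\end{itemize}
In that case $\Psi(\pi)=(\Psi(\sigma)\otimes\chi)\boxplus\tau[l]$.
\end{thm}

\begin{proof}
The equivalence of (i) and (ii) follows from \cite{JS,Sh}. Proposition \ref{P:main} shows that (i) implies (iv), and (iv) clearly implies (iii). Assume (iii). By Theorems \ref{T:tower}(i) and \ref{T:fun}, $\tau[l']$ is a summand of $\Psi(\pi)$ for some $l'\ge l$. By hypothesis $l'=l$, which is (i).
\end{proof}

\begin{thm}\label{T:central}
Let $\pi$ be a cuspidal representation of $G(V)$ with generic parameter. Then $\pi$ has a nonzero lift by a $\tau$-kernel of level $0$ if and only if $M(s,\pi)$ has a pole at $1/2$, and such a lift is cuspidal. If $\pi$ and $\tau$ are tempered, the condition holds if and only if $L^S(s,\tau,\rho)$ has a pole at $1$ and
\[ L^S(\tfrac12,\tau\times\Psi(\pi)^\vee)\neq0. \]
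\end{thm}

\begin{proof}
If there is a pole, we apply Proposition \ref{P:main}. Conversely, suppose that a lift by $\cE$ is nonzero. As above it is cuspidal, so $\pi$ is a $\tau$-lift of some $\sigma$, and $\Psi(\sigma)$ is generic. By Theorems \ref{T:tower}(ii) and \ref{T:fun}, $\sigma$ has no nonzero lift of negative even level.

Lemmas \ref{L:simple} and \ref{L:res}, applied to $\tau\otimes\chi_W$, give a representation $\cE^+$ whose constant term along $\GL_d$ gives back $\cE$. It defines kernels of level $2$ for $W$ and $V\oplus\HH^d$. Let $F$ be a lift of $\sigma$ by these kernels. By Theorem \ref{T:tower}(ii), the only constant term of $F$ that can be nonzero is the one along $\GL_d\times G(V)$. It is cuspidal with exponent $-1/2$, so $F$ is square-integrable.

Now use situation (C) for this parabolic subgroup, with $M=G(W)\times G(V)$. The form $\lambda_T$ is nonzero, by the choice of $\cE^+$. By Lemma \ref{L:def}(i), for some $F$ the constant term has a nonzero component in $\tau'|\cdot|^{-1/2}\otimes\pi$, with $\tau'$ unitary cuspidal. Proposition \ref{P:hecke} gives $\tau'=\tau$. By Langlands' spectral decomposition in relative rank one \cite{MW}, such a component of a square-integrable function can only come from a pole of $M(s,\pi)$ at $1/2$.

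For tempered data, the local operators are holomorphic and nonzero at $1/2$. So the last assertion follows from \eqref{E:GK}.
\end{proof}

\begin{cor}\label{C:all}
Let $\pi$ be a cuspidal representation of $G(V)$ with parameter $\tau_1[l_1]\boxplus\dots\boxplus\tau_r[l_r]$, where $l_1\le\dots\le l_r$. In Cases O and Sp, assume that $\tau_2,\dots,\tau_r$ have even degree and trivial central character. This is automatic if $G(V)$ is an odd orthogonal group and the parameter is generic. Then there are cuspidal representations $\pi_1,\dots,\pi_r=\pi$ of classical groups such that:
\begin{itemize}
\item $\Psi(\pi_i)$ is the twist of $\tau_1[l_1]\boxplus\dots\boxplus\tau_i[l_i]$ by a character;
\item for $i\ge2$, $\pi_i$ is a lift of $\pi_{i-1}$ of level $l_i$, by a kernel attached to the corresponding twist of $\tau_i$.
\end{itemize}
\end{cor}

\begin{proof}
Use descending induction on $i$ and Theorem \ref{T:main}. If $\tau_i$ is a character, which can happen only in Case U, the kernel is the classical theta kernel, and we use the classical theorem \cite{JW} instead.
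\end{proof}

\subsection{\bf End remarks.}
Three questions are not settled here. First, for orthogonal and symplectic groups we have not treated $\tau$ of odd degree or with nontrivial central character. The unramified computations of \S\ref{S:loc} would then involve Weil representations, and metaplectic groups would enter the induction. Second, the representation $\cE$ which produces $\pi$ depends on $\pi$. We determine its parameter, but not its position in the global packet. Third, we prove neither the irreducibility of the lifts nor a formula for their norms. Theorem \ref{T:central} is the nonvanishing statement that such an inner product formula should refine.

\end{document}
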